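# Effective Hilbert stability of smooth curves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over ℂ. Let C be a smooth connected projective curve of genus g, embedded by a normally generated line bundle L, and put V = H⁰(L). The *m-th Hilbert point* [C]ₘ is the quotient Symᵐ V → H⁰(Lᵐ), viewed as a point of a Grassmannian. Stability refers to SL(V) and the Plücker linearization. "Unstable" means not semistable.

Mumford [Mu] and Gieseker [G] proved that [C]ₘ is stable for m ≫ 0 when g ≥ 2 and deg L ≥ 2g+1. Their arguments give no bound on m. Alper, Fedorchuk and Smyth [AFS] ask for which finite m smooth pluricanonical curves have stable or semistable Hilbert points. They call this "a basic open problem in GIT since the pioneering work of Gieseker and Mumford".

The best previous results in arbitrary genus that I know are the following.

- A *generic* canonical or bicanonical curve is semistable for all m ≥ 2, and a *generic* bicanonical curve is stable for m ≥ 3 [AFS]. The method, due to Morrison and Swinarski [MS], starts from special curves with many automorphisms. It does not reach all smooth curves (see [AH, §3]).
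- A canonical curve lying on no quadric of rank at most 3 is semistable for m = 2, by Fedorchuk and Jensen [FJ]. They describe the question of which smooth canonical curves have (semi)stable m-th Hilbert points as "widely open".
- A bielliptic canonical curve is unstable for m ≤ (g−3)/2, and a generic one of odd genus is semistable for m ≥ (g−1)/2 [AFS2].

We prove the following results, which apply to every smooth curve.

**Theorem 1.** Let g ≥ 2, m ≥ 2 and d = deg L. If (m−1)(d−2g) > g, then [C]ₘ is stable. In particular, if d > 3g, then [C]ₘ is stable for all m ≥ 2.

The bound on m is sharp when d = 2g+2 and g is odd.

**Theorem 2.** Let ν, g, m ≥ 2 with (ν,g) ≠ (2,2). All smooth ν-canonical curves of genus g have stable m-th Hilbert point if and only if (ν,g,m) ≠ (2,3,2).

I recall the case ν = 2 as a conjecture of Morrison. See [Mo] for this circle of problems.

**Theorem 3.** Let C be a smooth non-hyperelliptic canonical curve and let m ≥ 7. If C is a double cover of a curve of genus h with (2m+1)h < g, then [C]ₘ is unstable. Otherwise [C]ₘ is stable.

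Thus all smooth canonical curves are stable for m ≥ max(7, (g−1)/2), and this is sharp for g ≥ 14. We do not obtain the classification of canonical curves for m ≤ 6.

**A related count.** To predict the critical values of the Hassett–Keel program, Hyeon [H, §3] computed Hilbert–Mumford indices exactly in m for curves y² = xʲ with 𝔾ₘ-action. He avoided Gröbner bases and asymptotics by counting independent monomials weight by weight: one per weight on a single branch, and two per weight on two branches.

**Method.** Our main lemma (Lemma 7) gives a lower bound, resembling this two-branch count, for arbitrary one-parameter subgroups, on curves with no symmetry. Its proof uses uniform position. We also use Mumford's convex hull of the weights [Mu] and, as in [AFS], averages of several weight estimates.

## 2. Products of linear series

In §§2–3, C has genus g ≥ 1 and function field K. We regard linear series as nonzero finite-dimensional subspaces of K, which we may rescale by K*. We write UW for the span of all products.

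Let K(W) be the field generated by ratios of elements of W. Call W *birational* if K(W) = K; this forces dim W ≥ 3. Let deg W be the degree of the moving part of W. Clifford's theorem and Riemann–Roch give
$$\deg W\ge\min(2k-2,\ k-1+g),\qquad k=\dim W.\tag{1}$$

Let W be birational, of dimension k and degree d. Let Γ be the moving divisor of a general s ∈ W. It consists of d distinct points and avoids any prescribed finite set. Its monodromy group is the full symmetric group [ACGH, III.1]. Hence, for fixed U ⊂ K, all subsets of Γ of a given size impose the same number of conditions on U. Castelnuovo's argument, which separates one point from the others by a product of two functions, gives
$$\dim (UU')|_\Gamma\ge\min(d,\ \dim U|_\Gamma+\dim U'|_\Gamma-1).\tag{2}$$
Since sU vanishes on Γ, we have for any fixed subspace X, possibly zero,
$$\dim(X+UW)\ge\dim U+\dim(X+UW)|_\Gamma.\tag{3}$$
Also dim W|_Γ = k−1, and dim U|_Γ = dim U for U ⊊ W. In particular,
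$$\dim W^n\ge\sum_{l=0}^n\min(d,\ l(k-2)+1).\tag{4}$$

**Lemma 4.** Let dim W = k.

(a) If W lies in a subfield F ⊃ ℂ and the F-span of U has dimension ρ, then dim UW ≥ dim U + ρ(k−1). In particular, dim UW ≥ dim U + k−1 always.

(b) Suppose U is birational and dim U > k. If W is not birational, or if deg W ≥ 2k−2, then dim UW ≥ dim U + 2(k−1).

*Proof.* (a) The bound dim U + k−1 follows by counting orders of vanishing at a point. In general, choose an F-basis of FU inside U and filter FU by the associated flag. The ρ graded pieces of U are nonzero subspaces of F. Apply the first bound to each.

(b) If W is not birational, apply (a) with F = K(W), noting that ρ ≥ 2. Otherwise, by (2) and (3), it suffices to show that dim U|_Γ ≥ k.

Any k−1 points of Γ are general points of C. So a general element of U vanishing on them is a general element of U. If dim U|_Γ < k, its moving divisor contains a k-th point of Γ, and these k points impose dependent conditions on U. As k ≤ dim U − 1, this contradicts the general position theorem [ACGH, III.1]. ∎

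## 3. Weight estimates

Let V be birational of dimension N, and let m ≥ 2. Fix a basis x₁,…,x_N with real weights r₁ ≤ … ≤ r_N, whose mean is μ. Put
$$V_k=\langle x_1,\dots,x_k\rangle,\qquad d_k=\deg V_k,\qquad\delta_k=r_{k+1}-r_k.$$
Normalize x₁ = 1. Let a₀ be the largest k for which V_k is not birational. Then 2 ≤ a₀ < N.

Let D(t) be the dimension of the span in K of the degree m monomials of weight at most t. Put P = dim Vᵐ. The least total weight of a monomial basis of Vᵐ is
$$w=mPr_N-\int_{mr_1}^{mr_N}D(t)\,dt.$$
By the Hilbert–Mumford criterion [AFS, §2], the Hilbert point is stable if and only if w < mPμ for every basis and all nonconstant weights. It is unstable if w > mPμ for some choice.

Call numbers S_p,…,S_{q−1} an *estimate on* [p,q] if, for our fixed weighted basis,
$$\int_{mr_p}^{mr_q}D(t)\,dt\ge\sum_{k=p}^{q-1}S_k\delta_k.$$
Estimates on adjacent intervals can be concatenated, and estimates on the same interval can be averaged. Since N(r_N − μ) = Σ kδ_k, the inequality w < mPμ for nonconstant weights follows from an estimate on [1,N] with
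$$S_k>\tau k\quad(1\le k<N),\qquad\text{where }\tau=mP/N.\tag{5}$$

**Lemma 5.** For k > a₀, an estimate on [k,k+1] is
$$S_k=mk+\sum_{l=2}^m\Big[(m-l+1)\min\big(d_k,\,l(k-2)+1\big)+(l-1)\min\big(d_{k+1},\,l(k-1)+1\big)\Big].$$

*Proof.* On m successive intervals of length δ_k, we have $D\ge\dim V_k^{m-j}V_{k+1}^j$, for j = 0,…,m−1. Build each product one factor at a time, starting with the copies of V_k. By (2) and (3), the l-th factor adds at least the first minimum if it is V_k, and at least the second if it is V_{k+1}. Sum over j. ∎

Small indices need a different argument. Fix a with 2 ≤ a < N. For I = (i₁,…,iₙ), put
$$V_I=V_{i_1}\cdots V_{i_n},\qquad |I|=\sum(i_l-1),\qquad r(I)=\sum r_{i_l}.$$
Let r̃ be the lower convex envelope of the points (k,r_k), 1 ≤ k ≤ a.

Define a path Πₙ of nondecreasing n-tuples from (1,…,1) to (a,…,a) as follows. For consecutive vertices p < q of r̃, pass from (p,…,p) to (q,…,q) by raising the last entry from p to q in unit steps, then the next-to-last entry, and so on. The path has n(a−1)+1 members, and I is its (|I|+1)-st member.

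**Lemma 6.** We have
$$\sum_{I\in\Pi_n}\big(nr_{a+1}-r(I)\big)\ge\frac{n(n(a-1)+1)}a\sum_{k\le a}k\delta_k.$$

*Proof.* Let μ_a be the mean of r₁,…,r_a. Direct summation gives
$$\sum_{I\in\Pi_n}r(I)=na\mu_a+n(n-1)\int_1^a\tilde r.$$
The integral equals Σ r̃(k) − (r₁+r_a)/2. By convexity, (r₁+r_a)/2 is at least the mean of the r̃(k). So the integral is at most (a−1)μ_a, and Σ r(I) ≤ n(n(a−1)+1)μ_a. Finally, $a(r_{a+1}-\mu_a)=\sum_{k\le a}k\delta_k$. ∎

**Lemma 7 (two-branch count).** Let a₀ ≤ a < N. If a > a₀, assume that d_{a+1} ≥ 2a−1 and that d_k ≥ 2k−2 for a₀ < k ≤ a. Then
$$S_k=\big(m^2+(m-1)^2(1-2/a)\big)k$$
is an estimate on [1,a+1]. The defining inequality is strict if r₁ < r_{a+1} = r_N and $\dim V^{m-1}>(2m-3)(a-1)+2$.

*Proof.* Let I be a nondecreasing m-tuple with last entry i ≤ a, and let I′ be I with its last entry deleted. We claim that
$$\dim(V_I+V_JV_{a+1})\ge|I|+|J|+2\quad\text{whenever }J\le I'\text{ entrywise}.\tag{6}$$

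If V_i is not birational, then V_I and V_J lie in F = K(V_i), and some y ∈ V_{a+1} does not. The sum V_I + yV_J is direct, so Lemma 4(a) gives (6).

Suppose V_i is birational. Multiply V_i by the other factors of V_I in decreasing order. By Lemma 4(b), each factor V_k adds at least 2(k−1) to the dimension, with one possible exception. If the first multiplication is by V_i itself, it adds at least 2i−3, by (4). Hence dim V_I ≥ |I| + |I′|. This proves (6) when |J| ≤ |I′| − 2.

In the remaining case, up to order, I = (H,j,i) and J = (H,l) with l ∈ {j−1, j}. Put U = V_jV_i + V_lV_{a+1}. Applying (2) and (3) with W = V_{a+1} gives
$$\dim U\ge l+\min(d_{a+1},\ i+j-1).\tag{7}$$
The right side equals l+i+j−1. The space U is birational and has dimension greater than a. So Lemma 4(b) gives
$$\dim UV_H\ge l+i+j-1+2|H|=|I|+|J|+2.$$
This proves (6).

Now let I be the last member of Πₘ with r(I) ≤ t. Let J be the last member of Πₘ₋₁ with r(J) + r_{a+1} ≤ t. Deleting the last entry maps Πₘ onto Πₘ₋₁, and any preimage of J has weight at most t. Therefore J ≤ I′. By (6), or by Lemma 4(a) if J does not exist,
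$$D(t)\ge\#\{I\in\Pi_m:r(I)\le t\}+\#\{J\in\Pi_{m-1}:r(J)+r_{a+1}\le t\}.\tag{8}$$
Integrate up to mr_{a+1} and apply Lemma 6 with n = m and n = m−1. This gives the estimate.

For strictness, let k ≤ a be the last index with r_k < r_N, and take t slightly below mr_N. Every tuple counted in (8) has first entry at most k. So the right side of (8) is at most (2m−3)(a−1)+2k. On the other hand, Lemma 4(b) gives
$$D(t)\ge\dim V_kV^{m-1}\ge\dim V^{m-1}+2k-2,$$
which is larger. ∎

**Proposition 8.** Let 1 ≤ γ ≤ min(g, N−2) be an integer and put a = max(a₀, γ+1). An estimate on [1,N] is
$$S_k=\begin{cases}\big(m^2+(m-1)^2(1-2/a)\big)k,&k\le a,\\ m^2k+m(m-1)(\gamma-\tfrac12),&k>a.\end{cases}$$
Moreover, $\dim V_k^m\ge mk+(m-1)(\gamma-1)$ for a < k ≤ N.

*Proof.* The hypotheses of Lemma 7 hold by (1). For k > a we have k ≥ γ+2. So, by (1), the two minima in Lemma 5 are at least k−1+γ and k+γ. The last assertion follows in the same way from (4). ∎

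## 4. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Since d ≥ 2g+1, the bundle L is normally generated. We have N = d+1−g and
$$\tau=m^2+m(m-1)(g-1)/N.$$
Apply Proposition 8 with γ = g. Clearly S_k > τk for k > a.

The hypothesis is equivalent to (m−1)N ≥ m(g+1). Since 1−2/a ≥ (g−1)/(g+1), it gives S_k ≥ τk for k ≤ a. Equality is possible only if a = g+1.

So w < mPμ, except possibly when a = g+1 and r_{a+1} = r_N. In that case
$$\dim V^{m-1}=(2m-3)g+(m-1)(d-2g)+1>(2m-3)g+2,$$
and the strictness clause of Lemma 7 applies. ∎

**Sharpness.** Let C be hyperelliptic and L = (g+1)g¹₂. Then $V=\langle1,x,\dots,x^{g+1},y\rangle$. Give y weight 1 and the other basis vectors weight 0. Then w ≥ P − (m(g+1)+1), so
$$(g+3)(w-mP\mu)\ge(m-1)\big(g(g+3)-2m(g+1)\big).$$
This is positive for 2 ≤ m ≤ (g+1)/2. For odd g, these are exactly the values of m that Theorem 1 omits. For g = 3 we have L = ω², so hyperelliptic bicanonical curves of genus 3 are unstable for m = 2.

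**Proof of Theorem 2.** Theorem 1 covers all triples except (2,3,2), (3,2,2) and (2,4,2). The first was just treated. The other two have m = 2 and (g,d) = (2,6) or (4,12).

For m = 2 we use a variant of Lemma 7. Suppose only that a ≥ a₀ and d_{a+1} ≥ 2a−1−e, where e ∈ {1,2}. By (7), inequality (8) holds after the last e members of Π₂ are discarded. The last two members are (a−1,a) and (a,a). So S_k = (5−2/a)k remains an estimate on [1,a+1] after two corrections: lower S_a by 2e, and lower S_{a−1} by e−1.

For birational V_k with k ≥ g+2, Lemma 5 gives S_k = 4k+2g−1.

*The case (g,d) = (2,6).* Here N = 5 and τ = 22/5. If a₀ = 4, Lemma 7 gives S_k = 9k/2 > τk.

Otherwise, Proposition 8 and the variant with (a,e) = (4,1) give the two estimates
$$(13/3,\ 26/3,\ 13,\ 19),\qquad(9/2,\ 9,\ 27/2,\ 16).$$
Average them with coefficients 4/7 and 3/7. We get S_k = 185k/42 for k ≤ 3 and S₄ = 124/7. These satisfy (5).

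*The case (g,d) = (4,12).* Here N = 9 and τ = 14/3. If a₀ ≥ 6, Proposition 8 gives S_k ≥ τk, with equality only when a₀ = 6 and k ≤ 6. The strictness clause handles this case, since dim V = 9 > 7.

If a₀ ≤ 5, we have three estimates, with the following values of S_k − τk.

| Estimate | k ≤ 5 | k = 6 | k = 7 | k = 8 |
|---|---|---|---|---|
| E₁ | −k/15 | 3 | 7/3 | 5/3 |
| E₂ | k/21 | −5/7 | −11/3 | 5/3 |
| E₃ | 0 | 0 | 7/3 | −1/3 |

Here E₁ is Proposition 8. The estimate E₂ is the variant with (a,e) = (7,2), followed by Lemma 5.

For E₃, use the variant with (a,e) = (6,1), but only up to t = r₆+r₇. From that point on its count equals 16, so stopping there lowers S₆ from 26 to 10. Continue along the chain
$$V_6V_7\subset V_6V_8\subset V_6V_9\subset V_7V_9\subset V_8V_9.$$
By (1)–(3), the dimensions are at least 16, 17, 18, 19, 20. This contributes 16δ₇ + 17δ₈ + 18δ₆ + 19δ₇ + 20δ₈. Hence (S₆,S₇,S₈) = (28,35,37).

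The combination E₁ + 2E₂ + 3E₃ of the rows is (k/35, 11/7, 2, 4). All entries are positive, so the corresponding average satisfies (5). ∎

## 5. Proof of Theorem 3

Now V = H⁰(ω_C) and N = g. By Noether's theorem, dim Vⁿ = (2n−1)(g−1) for n ≥ 2.

### 5.1. Instability

Let C → Y be a double cover, where Y has genus h ≥ 1. The involution splits V as V⁺ ⊕ V⁻. Here V⁺ = H⁰(ω_Y), and V⁻ = H⁰(Y,M) for a line bundle M of degree g−1. Put
$$P_0=h^0(M^m)=m(g-1)+1-h,\qquad P_1=P-P_0=(m-1)(g-1)+h-1.$$
Then
$$gP_1-mPh=(g-1)(m-1)\big(g-(2m+1)h\big)-(g-h).\tag{9}$$
For m ≥ 3, this is positive if g > (2m+1)h and negative otherwise.

Give V⁻ weight 0 and V⁺ weight 1. Then w ≥ P₁ and μ = h/g. This proves instability when g > (2m+1)h.

From now on, assume that m ≥ 7 and that every double cover C → Y satisfies g ≤ (2m+1)h.

If g = 3, the Hilbert–Mumford index of [C]ₘ is a positive multiple of that of the quartic equation of C. Smooth plane quartics are stable, so we may assume g ≥ 4. Fix a basis with nonconstant weights.

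### 5.2. A bounded deficit suffices

Put u = 2m²−m, so that τ = u(1−1/g). Call uk − S_k the *deficit* of an estimate at k. Put c = m² − 4m/3. For m ≥ 7,
$$c\ge\max\Big\{\binom m2+3m-3,\ \ 7m-11,\ \ (m-1)^2\Big\}.\tag{10}$$

**Lemma 9.** If some estimate on [1,g] has all deficits at most c, then w < mPμ.

*Proof.* The products $V_1^{m-1-j}V_kV^j$, ordered lexicographically by (j,k), form a chain. They give the estimate $\sum_{j=0}^{m-1}\dim V_kV^j$ on [1,g]. By Lemma 4(b) and Noether's theorem, this sum is at least
$$S'_k=(m-1)^2(g-1)+(2m-1)k-(2m-3).$$
Put ε = m/(g(m−1)) and G = (m−1)(g−1). The terms in k cancel in the following average:
$$(1-\varepsilon)(uk-c)+\varepsilon S'_k-\tau k=\varepsilon\Big(\frac{G-1}3-(m-2)\Big).$$
This is positive because G ≥ 3m−3. Apply (5). ∎

Write a = a₀ and F = K(V_a). Then K = F(x_{a+1}).

Since C is not hyperelliptic, Clifford's theorem gives d_k ≥ 2k−1 for 2 ≤ k < g. Also d_g = 2g−2. If all the minima in Lemma 5 were 2k−1 and 2k+1 respectively, the sum would be uk. They can fall short of these values only in the following ways:

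- The terms with l = 2 lose 2m in total.
- If k = 3, the term with l = 3 loses m−2.
- If k = g−1, the terms with l ≥ 3 lose a further $\binom m2-1$.

By (10), the deficits for k > a are at most c. It remains to treat k ≤ a.

### 5.3. The case [K:F] ≥ 3

The sum of the spaces $x_{a+1}^jV_a^{m-j}$, for j = 0, 1, 2, is direct. Apply Lemma 4(a) along Π_{m−j} in each summand, and then Lemma 6. We obtain the following estimate on [1,a+1]:
$$S_k=\Big(3m^2-6m+5-\frac{3m^2-9m+8}a\Big)k.$$
Its deficit is
$$\frac ka\Big(3m^2-9m+8-(m^2-5m+5)a\Big).$$
For a ≥ 3, this is at most 6m−7 ≤ c, and Lemma 9 applies.

For a = 2, choose a monomial basis of V₃ᵐ adapted to the chain $U_j=V_2^{m-j}V_3^j$. It gives an estimate on [1,3] in which S₁ is the total degree of the basis in x₁, and S₂ is its total degree in x₁ and x₂.

The basis contains all monomials of degree at most 2 in x₃. Hence S₁ ≥ (3m²−3m+2)/2, and the deficit at 1 is at most $\binom m2+m-1$.

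Next, $S_2=\sum_{j=0}^{m-1}\dim U_j$. Lemma 4(a) gives
$$\dim U_j\ge\dim V_3^j+(m-j)\min(3,j+1).$$
Since d₃ ≥ 5, inequality (4) bounds dim V₃ʲ below by 1, 3, 6 for j = 0, 1, 2, and by 5j−5 for j ≥ 3. Summing gives S₂ ≥ 4m²−9m+11. The deficit at 2 is at most 7m−11, so Lemma 9 applies again.

### 5.4. The case [K:F] = 2

Let Y be the curve with function field F, and let h ≥ 1 be its genus. Then V_a is birational on Y, so a ≥ 3. Put γ = min(h, a−2).

The sum $V_a^m+x_{a+1}V_a^{m-1}$ is direct. Apply Proposition 8 to V_a on Y in degrees m and m−1, and add the results. For k = a, use
$$m\dim V_a^m+(m-1)\dim V_a^{m-1}$$
together with the dimension bound in that proposition. Note that m² + (m−1)² = u − (m−1). Note also that (m−1)²(γ−1)/(γ+1) ≥ m−1 when γ ≥ 2. We obtain an estimate on [1,a+1] with
$$uk-S_k\le(m-1)\max\{0,\ k-2(m-1)(\gamma-1)\}.\tag{11}$$

If a ≤ (m−1)(2γ−1), these deficits are at most (m−1)², and Lemma 9 applies. This always happens when γ = a−2. We may therefore assume
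$$\gamma=h,\qquad a>(m-1)(2h-1)\ge(m-1)h.\tag{12}$$

**Subcase A: r_{a+1} ≤ μ.** This inequality says that
$$\sum_{k\le a}k\delta_k\le\sum_{k>a}(g-k)\delta_k.$$
So we still have an estimate on [1,g] after adding (m−2)k to S_k for k ≤ a and subtracting (m−2)(g−k) for k > a. We check that the new deficits are at most c.

For k ≤ a, inequality (11) and k ≤ (2m+1)h bound the new deficit by 2m+1.

For k > a, put j = g−k. By (12), k ≥ (m−1)h+2 ≥ 8. For j = 1 and j = 2, the list in §5.2 bounds the new deficits by $\binom m2+3m-3$ and 4m−4 respectively.

Let j ≥ 3. We have g ≤ (2m+1)h ≤ (5/2)(k−2), so j/2 ≤ k−3. Apply (1) to V_k², which has degree 2d_k and dimension at least 3k−3. Do the same for V_{k+1}². This gives
$$d_k\ge2k-2+j/2,\qquad d_{k+1}\ge2k+(j-1)/2.$$
So for l ≥ 3, the minima in Lemma 5 exceed 2k−1 and 2k+1 respectively by at least (j−3)/2. The new deficit is at most
$$2m-m(m-2)(j-3)/2+(m-2)j\le5m-6.$$
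By (10), Lemma 9 applies.

**Subcase B: r_{a+1} > μ.** First we show that V_a ⊂ V⁻. As a space of differentials, V_a = ωW with W ⊂ F. If ω⁺ is the invariant part of ω, then ω⁺W ⊂ V⁺. Since a > h, this forces ω⁺ = 0.

In our trivialization we thus have K = F ⊕ zF, with A := V⁻ ⊂ F and V⁺ = zB. Here B is the canonical series of Y. The space A is birational on Y and has dimension n = g−h ≥ a > 6h.

The weighted flag of V induces weighted flags on A and on V/A ≅ B. Denote them by (A_k, α_k) and (B_j, β_j), and denote their mean weights by μ⁻ and μ⁺. Then gμ = nμ⁻ + hμ⁺. Every β_j is at least r_{a+1} > μ, so μ⁺ > μ⁻.

Put
$$Q=mP_0+(m-1)P_1=\big(m^2+(m-1)^2\big)n+2m(m-1)(h-1).$$
We will prove that
$$w\le Q\mu^-+P_1\mu^+.\tag{13}$$
This finishes the proof. Indeed, Q + P₁ = mP, so (13) and (9) give
$$w-mP\mu\le(P_1-mPh/g)(\mu^+-\mu^-)<0.$$

Let D₀(t) and D₁(t) be the dimensions of the spans of products of weight at most t in Aᵐ and $A^{m-1}B$ respectively. Intersecting with F and projecting to zF shows that D ≥ D₀ + D₁.

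Apply Proposition 8 to A with γ = h. Let b ≥ h+1 be the index called a there. It is the same in degrees m and m−1. For D₀, use the degree m estimate.

For D₁, use the degree m−1 estimate on [1,b+1], with all spaces multiplied by B₁. This reaches $A_{b+1}^{m-1}B_1$. Then, for k = b+1,…,n in turn, do the following.

1. Raise the index of B in unit steps to j(k) = ⌈hk/n⌉.
2. If k < n, pass from $A_k^{m-1}$ to $A_{k+1}^{m-1}$ one factor at a time, as in Lemma 5.

By Lemma 4(b) on Y, the factor B_j adds at least 2(j−1) to each dimension in this chain. The final dimensions for D₀ and D₁ are therefore at least P₀ and P₁ = (m−1)n + m(h−1). Hence
$$w\le Q\alpha_n+P_1\beta_h-\sum_{k<n}T_k(\alpha_{k+1}-\alpha_k)-\sum_{j<h}T'_j(\beta_{j+1}-\beta_j),$$
with coefficients as follows. First,
$$T_k-\big(m^2+(m-1)^2\big)k=\begin{cases}\big((m-1)^2+(m-2)^2\big)(1-2/b)k,&k\le b,\\ (m-1)^2(2h-1)+2(m-1)(j(k)-1),&k>b.\end{cases}$$
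Second, if k_j is the first k > b with j(k) > j, then
$$T'_j=(m-1)k_j+(m-2)(h-1)+2(j-1).$$

Both expressions in the two-case formula are at least 2m(m−1)(h−1)k/n. For the first, use 1−2/b ≥ (h−1)/(h+1) and n ≥ 3(h+1). For the second, use j(k) ≥ (h−1)k/n and (m−1)² ≥ 2(m−1). Thus T_k ≥ Qk/n.

Since k_j > jn/h, we also have, for 1 ≤ j < h,
$$T'_j-P_1j/h\ge(1-j/h)\big((m-2)(h-1)-2\big)\ge0.$$
Summation by parts now gives (13), and Theorem 3 follows. ∎
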